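\documentclass{amsart}
\usepackage{amssymb,amsthm,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\sd}{\,\triangle\,}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Minimizers of eigenvalue sums]{Large scale regularity for minimizers of sums of Dirichlet eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the open sets of given volume which minimize the sum of the first $k$ Dirichlet eigenvalues, and we prove regularity estimates that are uniform in $k$. The free boundary is flat, with an algebraic rate, at all scales between the wavelength $k^{-1/n}$ and the diameter. In particular it lies within a bounded number of wavelengths of a radial graph with small Lipschitz constant. We also obtain a uniform perimeter bound, a power rate for the Hausdorff distance to a ball, and a power remainder in the expansion of the minimum.
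\end{abstract}

\maketitle

\section{Introduction}

The subject of this note is the shape optimization problem
\begin{equation}\label{prob}
\min\{\Sigma_k(\Omega):\ \Omega\subset\R^n \text{ open},\ |\Omega|=|B_1|\},\qquad \Sigma_k:=\lambda_1+\dots+\lambda_k,
\end{equation}
where $n\ge2$, the $\lambda_j$ are the eigenvalues of the Dirichlet Laplacian, and $k$ is large.

For fixed $k$ the theory is well developed. Minimizers exist and are bounded, by the work of Bucur \cite{Bu}, Mazzoleni and Pratelli \cite{MP}, and Bucur, Mazzoleni, Pratelli and Velichkov \cite{BMPV}. The eigenfunctions solve a vectorial version of the one-phase problem of Alt and Caffarelli \cite{AC}, and the free boundary is smooth outside a small singular set, as shown by Mazzoleni, Terracini and Velichkov \cite{MTV} and by Kriventsov and Lin \cite{KL}. The estimates in these papers depend on $k$.

As $k\to\infty$, the leading order of the minimum was found by Freitas \cite{F}. The second term in Weyl's law is a multiple of the perimeter, and this suggests that minimizers resemble isoperimetric sets. For the related problem of Riesz means, convergence to a ball was proved in classes of convex sets by Larson \cite{L} and by Frank and Larson \cite{FL1}, and for disjoint unions of convex sets in \cite{FL2}. The question for general open sets is posed in \cite{FL2,Ba}. As explained in \cite{FL2}, what is missing is regularity of the optimal sets that is uniform in the spectral parameter. One cannot expect an explicit solution, since Baur \cite{Ba} showed that the ball fails to solve \eqref{prob} for infinitely many $k$.

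Our aim is to establish uniform regularity, in quantitative form, at all scales above the wavelength
$$h:=k^{-1/n}.$$
We normalize a minimizer by adding to it every ball that it contains up to a null set. The volume is unchanged, so the new set is again a minimizer. Our main result is the following.

\begin{thm}\label{main}
There are constants $\alpha\in(0,1)$, $C$ and $k_0$, depending only on $n$, such that for $k\ge k_0$ every minimizer $\Omega_k$ of \eqref{prob} satisfies, after a translation,
\begin{equation}\label{haus}
B_{1-Ch^\alpha}\subset\Omega_k\subset B_{1+Ch^\alpha},
\end{equation}
and
\begin{equation}\label{lip}
\big||x|-|y|\big|\le C\,h^\alpha\,(h+|x-y|)^{1-\alpha}\qquad\text{for all } x,y\in\p\Omega_k.
\end{equation}
\end{thm}

Inequality \eqref{lip} says that at scale $r\ge h$ the slope of the free boundary, relative to the sphere, is at most $C(h/r)^\alpha$. It gives a Lipschitz estimate up to a layer whose thickness is of the order of the wavelength.

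\begin{cor}\label{graph}
For each $\eps\in(0,1)$ there is a function $g$ on $\p B_1$, with Lipschitz constant at most $\eps$, such that
$$\{|x|<g(x/|x|)\}\subset\Omega_k\subset\{|x|\le g(x/|x|)+C(n,\eps)\,h\}.$$
\end{cor}

Our second theorem concerns the perimeter and the value of the minimum.

\begin{thm}\label{second}
Every minimizer of \eqref{prob} has perimeter $P(\Omega_k)\le C(n)$. Moreover, there is $b=b(n)>0$ such that
$$\Sigma_k(\Omega_k)=\frac{n}{n+2}\,\frac{4\pi^2}{|B_1|^{4/n}}\,k^{1+2/n}\left(1+b\,h+O(h^{1+1/30})\right).$$
\end{thm}

A set of volume $|B_1|$ which maximizes the Riesz mean $\sum_j(\lambda-\lambda_j)_+=\max_k(k\lambda-\Sigma_k)$ solves \eqref{prob} for some $k$, comparable to $\lambda^{n/2}$ when $\lambda$ is large. Hence the geometric estimates above also hold for these maximizers, with $h=\lambda^{-1/2}$. We point out what is not proved here: the exponent $\alpha$ is small and presumably not optimal, we do not identify $b$ with the Weyl coefficient of the ball, and \eqref{lip} gives no information below the scale $h$.

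The proof treats a minimizer as an almost minimizer of two different energies. Below the wavelength the energy is of Bernoulli type, and we use inward variations as in \cite{AC,Bu,MTV} and harmonic replacements as in \cite{DT,DS}. Above the wavelength it is a multiple of the perimeter, up to an algebraic error. The multiple is not computed. Instead we select the cheapest piece of the free boundary of the minimizer itself, and we build competitors out of reflected copies of this piece. The density estimates follow the scheme of Caffarelli and C\'ordoba \cite{CC}. The final iteration, which stops at the microscopic scale, is of the kind used by Avellaneda and Lin \cite{AL}, Savin \cite{S}, and Armstrong and Smart \cite{AS}.

The plan of the paper is the following. In Section 2 we introduce the energy and prove that it is coercive. Section 3 contains the density estimates. In Section 4 we compare the energy with the perimeter, and obtain Theorem \ref{second} and \eqref{haus}. The improvement of flatness, which gives \eqref{lip}, is carried out in Section 5.

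\section{The energy}

A constant is universal if it depends only on $n$, and $c,C$ denote positive universal constants. We write $[E]_t$ for the open $t$-neighborhood of a set $E$. The Dirichlet Laplacian of an open set $O$ is $H_O$, and $H_0:=H_{\R^n}$. Comparison with the free heat kernel gives the bound
\begin{equation}\label{heat}
\chi_{[0,\lambda]}(H_O)(x,x)\le C\lambda^{n/2}
\end{equation}
for the kernel of the spectral projection. We set
$$L:=(2\pi)^{-n}\int(1-|\xi|^2)_+\,d\xi,\qquad \rho:=(2\pi)^{-n}|B_1|=\left(1+\frac n2\right)L.$$

\subsection{Almost minimality}
In order to cut and paste, we relax the orthonormality of the eigenfunctions.

\begin{defn}
A {\it state} is a pair $(A,V)$, with $A$ open and $V=(v_j)\in H^1_{loc}(\R^n,\ell^2)$ real, such that $\varphi v_j\in H^1_0(A)$ for all $\varphi\in C_0^\infty(\R^n)$, and
$$\sum_j\left(\int v_jf\right)^2\le\int f^2\qquad\text{for all compactly supported } f\in L^2.$$
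Its energy density is $e:=|\nabla V|^2-|V|^2+L\chi_A$. If $A$ is bounded we call the state {\it bounded}, and we set
$$J(A,V):=\int e,\qquad N(V):=\int|V|^2.$$
\end{defn}

Two states have $e\equiv0$. One is the {\it empty state} $(\emptyset,0)$. The other is the {\it free state} $(\R^n,V^0)$, where $V^0$ is a real orthonormal basis of the space of functions with Fourier support in $B_1$. It satisfies $|V^0|^2=\rho$ and $|\nabla V^0|^2=\rho-L$.

Let $m_0:=0$ and
\begin{equation}\label{mk}
m_k:=\min\{\Sigma_k(A)-k+L|A|:\ A \text{ open},\ 0<|A|<\infty\}.
\end{equation}
By scaling, the minimizers in \eqref{mk} are dilations of those in \eqref{prob}. From now on $\Omega$ is a normalized minimizer in \eqref{mk}, $U=(u_1,\dots,u_k)$ is the vector of its first $k$ orthonormal eigenfunctions, and
$$\Gamma:=\p\Omega,\qquad \rho|B_R|=k.$$
In these units the wavelength is of order $1$, and $R$ is comparable to $1/h$.

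The Berezin--Li--Yau inequality \cite{Be,LY} gives $m_k\ge0$. Stationarity under dilations gives $2\Sigma_k(\Omega)=nL|\Omega|$, that is
\begin{equation}\label{virial}
\rho|\Omega|=k+m_k,\qquad \Sigma_k(\Omega)=\frac n{n+2}(k+m_k).
\end{equation}
Let $\Omega^j$ be a minimizer for $m_j$. By removing an eigenfunction, adding one, or adding a distant copy of $\Omega^1$, we find
\begin{equation}\label{steps}
\lambda_{j+1}(\Omega^{j+1})-1\le m_{j+1}-m_j\le\min\{\lambda_{j+1}(\Omega^j)-1,\ m_1\}.
\end{equation}
Hence $|m_{j+1}-m_j|\le C$ and $\lambda_k(\Omega)\le C$, and then $|U|\le C$ by \eqref{heat}.

Let $\Lambda$ be the least number such that $\Lambda\ge1/R$ and $m_k\le m_j+\Lambda|j-k|$ for all $j\ge0$. We have just seen that $\Lambda\le C$. For a bounded state, $\int|\nabla V|^2=\sum\theta_i\lambda_i(A)$ with $0\le\theta_i\le1$ and $\sum\theta_i=N(V)$. So $J(A,V)$ is at least the value at $N(V)$ of the linear interpolation of the $m_j$, and we obtain the almost minimality property
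\begin{equation}\label{almost}
m_k=J(\Omega,U)\le J(A,V)+\Lambda|N(V)-k|.
\end{equation}
The choice $V=\varphi V^0$, with $\varphi$ a radial cutoff of unit width such that $N(V)=k$, gives
\begin{equation}\label{upper}
m_k\le CR^{n-1}.
\end{equation}

\subsection{Coercivity}
We need some interior estimates for kernels. They are of a classical type, see Safarov \cite{Sa}. In this subsection $\mu$ is a number with $c\le\mu\le C$, $H=H_O$ and $d=d(x):=\dist(x,\R^n\setminus O)$.

\begin{lem}\label{kernel}
Let $x\in O$. If $f\in C^{1,1}([0,\infty))$ has bounded support, then
$$\|f(H)(x,\cdot)-f(H_0)(x,\cdot)\|_{L^2}+|f(H)(x,x)-f(H_0)(x,x)|\le C_f(1+d)^{-2},$$
with $C_f$ depending on $n$ and on the norm and support of $f$. Moreover,
$$|(H-\mu)_-(x,x)-L\mu^{1+n/2}|\le C(1+d)^{-2}.$$
\end{lem}

\begin{proof}
By \eqref{heat} we may assume $d\ge1$. If $G$ is even, $|G(\tau)|\le C(1+|\tau|)^{-n-1}$, and $\hat G$ is supported in $(-d,d)$, then $G(\sqrt H)(x,\cdot)=G(\sqrt{H_0})(x,\cdot)$ by the finite speed of propagation for the wave equation. Let $\psi$ be an even Schwartz function with $\hat\psi$ supported in $(-1,1)$ and equal to $1$ near $0$. Write $F_d:=F*(d\,\psi(d\,\cdot))$. This operation preserves polynomials.

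For $F(\tau)=f(\tau^2)$ we have $|F-F_d|\le C_fd^{-2}(1+|\tau|)^{-n-1}$, and the first claim follows from \eqref{heat}.

The function $F(\tau)=(\mu-\tau^2)_+$ is Lipschitz, and it is a polynomial on each interval that avoids $\pm\sqrt\mu$. Thus
$$|F-F_d|\le G:=Cd^{-1}\sum_\pm\psi_1(d(\tau\pm\sqrt\mu)),$$
for any even $\psi_1$ comparable to $(1+|\tau|)^{-n-1}$. We can take $\hat\psi_1$ supported in $(-1,1)$, after convolving with a suitable nonnegative Schwartz function. Then the two diagonal values of $F$ differ by at most $2G(\sqrt{H_0})(x,x)\le Cd^{-2}$.
\end{proof}

The perimeter at unit scale of a bounded measurable set $E$ is
$$\mathcal P(E):=\int_{B_1}|E\sd(E+z)|\,dz.$$
The integrand is subadditive in $z$, hence
\begin{equation}\label{scale}
\int_{B_t}|E\sd(E+z)|\,dz\le Ct^{n+1}\mathcal P(E),\qquad t\ge1.
\end{equation}
The left side is at least $2|E||B_t|-2|E|^2$. Taking the least $t\ge1$ with $|B_t|\ge2|E|$, we get
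\begin{equation}\label{iso}
\mathcal P(E)\ge c\min\{|E|,|E|^{1-1/n}\}.
\end{equation}

Let $(A,V)$ be a bounded state with $A\subset O$. The operator $\gamma:=\sum v_j\otimes v_j$ satisfies $0\le\gamma\le\chi_A$. Therefore both terms in
$$\mathcal D:=\Tr\,(H-\mu)_+\gamma+\Tr\,(H-\mu)_-(\chi_A-\gamma)$$
are nonnegative, and we have the identity
\begin{equation}\label{ident}
\mathcal D=\int|\nabla V|^2-\mu N(V)+\int_A(H-\mu)_-(x,x)\,dx.
\end{equation}
For $O=\R^n$ this is the remainder in the Berezin--Li--Yau inequality, which was estimated in a different way by Frank, Larson and Pfeiffer \cite{FLP}.

\begin{prop}\label{coercive}
Every bounded state satisfies $J(A,V)\ge c\,\mathcal P(A)$. If $O\supset A$ is bounded and $K:=O\setminus A$, then
$$\mathcal D\ge c\,\mathcal P(K)-C\int_K(1+d)^{-2}dx.$$
\end{prop}

\begin{proof}
Let $f(\lambda):=(1-\lambda/\mu)_+^2$. Let $g$ be a nondecreasing $C^{1,1}$ function, equal to $(\lambda/\mu-1)_+^2$ for $\lambda\le3\mu/2$ and to $1$ for $\lambda\ge2\mu$. For bounded $E\subset O$ consider the Hilbert--Schmidt norm
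\begin{align*}
I_H(E)&:=\|f^{1/2}(H)\,\chi_E\,g^{1/2}(H)\|_{HS}^2\\
&=\int_Ef(H)(x,x)\,dx-\int_E\int_Ef(H)(x,y)\,(1-g)(H)(x,y)\,dx\,dy.
\end{align*}
We split $\chi_A=\gamma+(\chi_A-\gamma)$. Both operators lie between $0$ and $1$, so
$$I_H(A)\le2\Tr g(H)\gamma+2\Tr f(H)(\chi_A-\gamma)\le C\mathcal D.$$
If $O=\R^n$ and $\mu=1$, then $\mathcal D=J(A,V)$. If $O$ is bounded, then $I_H(A)=I_H(K)$ because $fg=0$, and Lemma \ref{kernel} and \eqref{heat} give
$$|I_H(K)-I_{H_0}(K)|\le C\int_K(1+d)^{-2}dx.$$
It remains to show that $I_{H_0}(E)\ge c\,\mathcal P(E)$. We have
$$I_{H_0}(E)=c\int|\hat\chi_E(p)|^2W(p)\,dp,\qquad W(p):=\int f(|\xi|^2)\,g(|\xi+p|^2)\,d\xi.$$
Let $t=\min\{|p|,\sqrt\mu\}$. Integrating only over the $\xi$ with $t/8<\sqrt\mu-|\xi|<t/4$ and $2\,\xi\cdot p\ge|\xi||p|$, we see that $W(p)\ge c\min\{|p|^5,1\}$. Fix $z\in B_1$ and set
$$M_j:=(2\pi)^{-n}\int|\hat\chi_E(p)|^2\,(2-2\cos(p\cdot z))^j\,dp.$$
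Then $M_3\le CI_{H_0}(E)$ and $M_1=|E\sd(E+z)|$. The two differences $\chi_E(x\pm z)-\chi_E(x)$ never have opposite signs, hence
$$M_2=\int|\chi_E(x+z)+\chi_E(x-z)-2\chi_E(x)|^2dx\ge2M_1.$$
Since $M_2^2\le M_1M_3$, we conclude that $M_1\le M_3\le CI_{H_0}(E)$.
\end{proof}

\section{Density estimates}

In this section we show that both $\Omega$ and its complement have uniform density at points of $\Gamma$, first at the wavelength and then up to scale $1/\Lambda$. We use this to prove that $\Lambda$ is almost as small as $1/R$.

We begin with the effect of filling a hole. In the next lemma $\mathcal D$ refers to the state $(\Omega,U)$ and to the operator $H=H_O$.

\begin{lem}\label{fill}
Let $O\supset\Omega$ be open and bounded, and $K:=O\setminus\Omega$. The inequality
\begin{equation}\label{filling}
\mathcal D+\int_K(H-\mu)_-(x,x)\,dx\le L|K|
\end{equation}
holds for $\mu=\lambda_k(O)$, and $c\le\lambda_k(O)\le C$ if $|K|\le C$. If $\Lambda\le1/2$, it also holds for some $\mu\in[1-\Lambda,1+\Lambda]$.
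\end{lem}

\begin{proof}
By \eqref{ident}, inequality \eqref{filling} is equivalent to
\begin{equation}\label{fill2}
\Sigma_k(\Omega)-\mu k\le-\Tr(H-\mu)_-+L|K|.
\end{equation}
For $\mu=\lambda_k(O)$ this reads $\Sigma_k(\Omega)\le\Sigma_k(O)+L|K|$, which holds by minimality. Also $\lambda_k(O)\le\lambda_k(\Omega)\le C$, and $k\le C\lambda_k(O)^{n/2}|O|$ by \eqref{heat}.

Now let $\mu$ be the point of $[1-\Lambda,1+\Lambda]$ nearest to $\lambda_k(O)$, and assume $\mu\ne\lambda_k(O)$. If $j$ is the number of eigenvalues of $O$ below $\mu$, then $\Lambda|j-k|=(\mu-1)(k-j)$. So \eqref{almost}, for the first $j$ eigenfunctions of $O$, is exactly \eqref{fill2}.
\end{proof}

\subsection{Estimates at the wavelength}

\begin{lem}\label{micro}
In every ball of radius $1$ we have
$$\int_{B_1(x)}|\nabla U|^2\le C,\qquad P(\Omega,B_1(x))\le C.$$
There are universal $r_0\ge2$ and $\delta>0$ such that
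$$|B_{r_0}(x)\cap\Omega|\ge\delta,\qquad|B_{r_0}(x)\setminus\Omega|\ge\delta\qquad\text{for all }x\in\Gamma.$$
\end{lem}

\begin{proof}
Let $x=0$. The equations for the $u_j$ give, for Lipschitz $\varphi$,
\begin{equation}\label{cacc}
\int|\nabla(\varphi U)|^2=\sum_j\lambda_j\int\varphi^2u_j^2+\int|\nabla\varphi|^2|U|^2.
\end{equation}
This proves the gradient bound.

\smallskip
{\it Step 1: Perimeter.} Let $q:=|U|$, $0<t<1$, and let $\varphi\in C_0^\infty(B_2)$ be a cutoff of $B_1$. We use \eqref{almost} with $A=\Omega\cap\{q>t\varphi\}$ and $V=(1-t\varphi/q)_+U$. In $A$ we have
$$|\nabla V|^2\le|\nabla U|^2-|\nabla q|^2+|\nabla(q-t\varphi)|^2,$$
and $|N(V)-k|\le Ct$. It follows that
$$\int_{B_1\cap\Omega\cap\{q\le t\}}(|\nabla q|^2+L)\le Ct.$$
So the functions $\min\{q/t,1\}$ have total variation at most $C$ in $B_1$, and they converge to $\chi_\Omega$ as $t\to0$.

\smallskip
{\it Step 2: Density of $\Omega$.} Let $0\le\varphi\le1$. By \eqref{cacc}, and \eqref{almost} for $(\Omega\cap\{\varphi>0\},\varphi U)$,
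$$|\Omega\cap\{\varphi=0\}|\le C\int(|\nabla\varphi|^2+1-\varphi^2)|U|^2.$$
With $y(r):=\int_{B_r}|U|^2$, this gives $|\Omega\cap B_r|\le C(r'-r)^{-2}y(r')$ for $r<r'\le1$. By H\"older's inequality, the Sobolev inequality with exponent $2n/(n-1)$, and \eqref{cacc},
$$y(r)\le C\left((r'-r)^{-2}y(r')\right)^{1+1/n}.$$
If $|\Omega\cap B_1|$ is small then so is $y(1)$, and De Giorgi's iteration gives $y(1/2)=0$. Then $\Omega\cap B_{1/4}=\emptyset$, so $0\notin\Gamma$.

\smallskip
{\it Step 3: H\"older continuity.} Let $v$ be a linear combination of $u_1,\dots,u_k$ with $\|v\|_{L^2}\le1$. We claim that $[v]_{C^{1/2}(\R^n)}\le C$.

Given a ball $B$ of radius $r\le1$, apply \eqref{filling} with $O=\Omega\cup B$ and $\mu=\lambda_k(O)$. Write $v=v_1+v_2$ with $v_1:=\chi_{[0,2\mu]}(H)v$. Then
$$\int|\nabla v_2|^2\le2\langle v,(H-\mu)_+v\rangle\le2\mathcal D\le Cr^n,$$
while $|\Delta v_1|\le C$ in $B$ by \eqref{heat}. So the harmonic replacement $\bar v$ of $v$ in $B$ satisfies $\int_B|\nabla(v-\bar v)|^2\le Cr^n$. Hence, for concentric balls and $\theta<1$,
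$$\int_{B_{\theta r}}|\nabla v|^2\le C\theta^n\int_{B_r}|\nabla v|^2+Cr^n.$$
Since $\int|\nabla v|^2\le C$, iteration gives $\int_{B_r}|\nabla v|^2\le Cr^{n-1}$, and the claim follows from Morrey's lemma.

\smallskip
{\it Step 4: Density of the complement.} Suppose $|B_{r_0}\setminus\Omega|<\delta$. Apply \eqref{filling} with $O=\Omega\cup B_{r_0}$ and $\mu=\lambda_k(O)$. The projection $\gamma$ on the span of the $u_j$ satisfies $\Tr(H-\mu)_-(1-\gamma)\le L\delta$. Let $f(\lambda)=(1-\lambda/\mu)_+^2$ and
$$\psi:=f(H)(0,\cdot),\qquad\psi_0:=f(H_0)(0,\cdot).$$
Then
$$\|(1-\gamma)\psi\|_{L^2}\le\|(1-\gamma)f^{1/2}(H)\|_{HS}\,\|f^{1/2}(H)(0,\cdot)\|_{L^2}\le C\sqrt\delta,$$
and by Lemma \ref{kernel} we get $\|\gamma\psi-\psi_0\|_{L^2}\le C\sqrt\delta+Cr_0^{-2}$. The functions $\gamma\psi$ and $\psi_0$ have universally bounded $C^{1/2}$ seminorms, and $\psi_0(0)\ge c$. So if $r_0$ is large and $\delta$ is small, then $\gamma\psi>0$ near $0$. But $\gamma\psi=0$ a.e. outside $\Omega$. By our normalization $0\in\Omega$, so $0\notin\Gamma$.
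\end{proof}

Integrating the perimeter bound over the centers of the balls, we find
\begin{equation}\label{per}
P(\Omega,E)\le C\,|[\Gamma]_1\cap[E]_1|\qquad\text{for every Borel set }E.
\end{equation}

\subsection{Estimates at larger scales}

\begin{prop}\label{density}
Let $r_*:=\max\{r_0,c_*/\Lambda\}$, with $c_*$ small universal. For $x\in\Gamma$ and $r_0\le r\le r_*$,
\begin{equation}\label{dens}
|B_r(x)\cap\Omega|\ge cr^n,\qquad|B_r(x)\setminus\Omega|\ge cr^n.
\end{equation}
For $x\in\R^n$ and $1\le t\le r\le r_*$,
\begin{equation}\label{mink}
|[\Gamma]_t\cap B_r(x)|\le Ctr^{n-1},\qquad|[\Gamma]_t|\le CtR^{n-1}.
\end{equation}
\end{prop}

\begin{proof}
Let $x=0$, $r\ge2$, and let $E_r$ be either $B_r\setminus\Omega$ or $B_r\cap\Omega$. We claim that
\begin{equation}\label{key}
\mathcal P(E_r)\le C\int_{E_r}(1+r-|y|)^{-2}dy+C\Lambda|E_r|.
\end{equation}
This is trivial if $\Lambda>1/2$. For $E_r=B_r\setminus\Omega$ it follows from the last part of Lemma \ref{fill} with $O=\Omega\cup B_r$, together with Lemma \ref{kernel} and Proposition \ref{coercive}.

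For $E_r=B_r\cap\Omega$, take $\varphi_1^2+\varphi_2^2=1$ with $\varphi_1=1$ in $B_{r-1}$, $\varphi_1=0$ outside $B_r$, and $|\nabla\varphi_i|\le C$. Then
$$J(E_r,\varphi_1U)+J(\Omega\setminus\overline B_{r-1},\varphi_2U)\le m_k+C|E_r\setminus B_{r-1}|.$$
The first term is at least $c\,\mathcal P(E_r)$, and the second is at least $m_k-C\Lambda|E_r|$. This proves \eqref{key}.

Now let $0\in\Gamma$ and $v(r):=|E_r|$, so that $v(r)\ge\delta$ for $r\ge r_0$. By \eqref{iso}, the left side of \eqref{key} is at least $cv^{1-1/n}$. For $r\le c_*/\Lambda$ it absorbs the last term. We integrate in $r$ and obtain
$$y(t):=\int_{r_0}^tv(r)^{1-1/n}dr\le Cv(t).$$
Thus $y'\ge cy^{1-1/n}$ and $y>0$ for $t>r_0$. This gives $v(t)\ge c(t-r_0)^n$, and \eqref{dens} follows.

For \eqref{mink} we may assume $t\ge r_0$. If $y\in[\Gamma]_t$ then, by \eqref{dens},
$$\int_{B_{2t}}|\chi_\Omega(y+z)-\chi_\Omega(y)|\,dz\ge ct^n.$$
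We integrate in $y$ and use \eqref{scale}. We get $|[\Gamma]_t\cap B_r|\le Ct\,\mathcal P(\Omega\cap B_{3r})$ and $|[\Gamma]_t|\le Ct\,\mathcal P(\Omega)$. Finally $\mathcal P(\Omega\cap B_{3r})\le Cr^{n-1}$ by \eqref{key}, and $\mathcal P(\Omega)\le Cm_k\le CR^{n-1}$.
\end{proof}

By a covering argument, \eqref{mink} remains true when $r_*$ is multiplied by a fixed constant. The next proof combines this estimate with Courant's bracketing method.

\begin{prop}\label{lambda}
For each $\eps>0$ we have $\Lambda\le C(n,\eps)R^{\eps-1}$.
\end{prop}

\begin{proof}
Suppose that, for some $p\in[0,1)$,
\begin{equation}\label{boot}
|m_{j+1}-m_j|\le Cj^{-p/n}\qquad\text{for all }j\ge1.
\end{equation}
This is true for $p=0$. In this proof constants may depend on $p$. Using \eqref{boot} for $j\ge k/2$, and \eqref{upper} for $j<k/2$, we find $\Lambda\le CR^{-p}$. Hence \eqref{mink} holds for $t\le CR^p$.

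Consider closed dyadic cubes of side at least $1$. We cover $\Omega$ by the maximal ones contained in $\Omega$ and the unit ones that meet $\Gamma$. Let $N_t$ be the number of cubes of side $t$ in this family. Each of them lies in $[\Gamma]_{Ct}$, so
$$N_t\le C(R/t)^{n-1}\quad(t\le R^p),\qquad N_t\le C\min\{M,(R/t)^n\}\quad(t>R^p),$$
where $M:=R^{(1-p)(n-1)}$. By Dirichlet--Neumann bracketing, for $\mu\le2$ and large $R$,
$$\Big|\#\{\lambda_j(\Omega)<\mu\}-\rho\mu^{n/2}|\Omega|\Big|\le C\sum_tt^{n-1}N_t\le CR^{n-1}(\log R+M^{1/n})\le CR^{n-p'},$$
with $1-p':=(1-p)(1-1/n)$. Since $\rho|\Omega|=k+O(R^{n-1})$, we deduce that
$$|\lambda_k(\Omega)-1|+|\lambda_{k+1}(\Omega)-1|\le CR^{-p'}$$
for all large $k$. By \eqref{steps}, inequality \eqref{boot} holds with $p'$ in place of $p$. After finitely many steps $p\ge1-\eps$.
\end{proof}

\section{Comparison with the perimeter}

Throughout this section $w$ is a parameter larger than a universal constant, and
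$$\ell:=w^3,\qquad T:=w^4,\qquad s:=w^9.$$
We assume that $s\le r_*$. The letter $e$ without subscript is the energy density of $(\Omega,U)$. A {\it grid} is a tiling by translates of a cube, with any position and orientation. A state is {\it tame} if $|V|$ and the integrals of $|\nabla V|^2$ over unit balls are universally bounded. The empty state, the free state and $(\Omega,U)$ are tame.

\subsection{Gluing}
We use the IMS localization formula. For $t\in\{\ell,s\}$ fix a smooth even function $\theta\ge0$, positive exactly on $\{|\tau|<t/2+w\}$, with
$$\sum_{j\in\mathbb Z}\theta^2(\tau-jt)=1,\qquad w|\theta'|+w^2|\theta''|\le C.$$
To a cube $Q$ of side $t$ we associate $\phi_Q:=\prod\theta(x_i)$, in coordinates adapted to $Q$, and the slightly larger cube $Q^+:=\{\phi_Q>0\}$. If $G$ is a union of cubes of a grid, let $\zeta_G:=\sum_{Q\subset G}\phi_Q^2$.

Let $\zeta$ be such a function, or a product of two of them. Then $|\nabla\sqrt\zeta|^2+|\Delta\zeta|\le Cw^{-2}$. If $\zeta V$ has bounded support, then
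\begin{equation}\label{ims}
\int|\nabla(\sqrt\zeta\,V)|^2=\int\zeta|\nabla V|^2+\int\left(|\nabla\sqrt\zeta|^2-\tfrac12\Delta\zeta\right)|V|^2.
\end{equation}
The Fourier transforms of the functions $\sqrt\zeta\,u_j$ have squared moduli that add up to at most $\int_\Omega\zeta$. Hence $\int|\nabla(\sqrt\zeta\,U)|^2-\zeta|U|^2\ge-L\int_\Omega\zeta$, and
\begin{equation}\label{locber}
\int\zeta e\ge-Cw^{-2}|\{0<\zeta<1\}|.
\end{equation}

Suppose that a tame state $(A_Q,V_Q)$, with density $e_Q$, is assigned to each cube of a grid. Let $G_i$ be the union of the cubes which carry the same state $(A_i,V_i)$. The {\it glued state} is
$$A:=\bigcup_Q(A_Q\cap Q^+),\qquad V:=\left(\sqrt{\zeta_{G_i}}\,V_i\right)_i.$$
It is a state because $\sum\zeta_{G_i}=1$, and it is tame. Let $Y$ be the union of the overlaps $Q^+\cap Q'^+$ of cubes with different states, and let $X$ be the union of the sets $(A_Q\sd A_{Q'})\cap Q^+\cap Q'^+$. If $A$ is bounded, then \eqref{ims} gives
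\begin{equation}\label{glue}
J(A,V)\le\sum_Q\int\phi_Q^2\,e_Q+L|X|+Cw^{-2}|Y|.
\end{equation}
If the assignment is periodic in $x'=(x_1,\dots,x_{n-1})$, free for $x_n$ very negative and empty for $x_n$ very positive, then \eqref{glue} holds in a period.

\subsection{The surface tension}
A {\it crossing} is a stack of cubes of side $\ell$,
$$Q_i=Q_0+i\ell\nu,\qquad0\le i\le m\le w,$$
with $\nu$ a unit normal to a face of $Q_0$, such that $Q_0^+\subset\Omega$ and $Q_m^+\cap\Omega=\emptyset$. Its {\it cost} is $\ell^{1-n}\sum_i\mathcal E(Q_i)$, where
$$\mathcal E(Q):=\int\phi_Q^2\,e+C_0\frac{\ell^{n-1}}w+L\,\big|[\Gamma]_{4nw}\cap[\p Q]_{4nw}\big|.$$
Here $C_0$ is large universal, so that $\mathcal E\ge0$ by \eqref{locber}. Let $\sigma_0>0$ be the energy per unit area of the state $(\{x_n<0\},\min\{x_n^-,1\}V^0)$, a universal number. We define
$$\sigma:=\min\{\sigma_0,\ \text{infimum of the costs of all crossings}\}.$$
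This number depends on $\Omega$ and $w$. It will serve in both the lower and the upper bound.

\begin{lem}[Lower bound]\label{lower}
Let $G$ be a union of cubes $S$ of a grid of side $s$. Let $M$ be the number of cubes of $G$ that meet $\Gamma$ or touch a cube not in $G$. Then
$$\int\zeta_Ge\ge\sigma\sum_{S\subset G}|D\chi_\Omega(S)|-CM\frac{s^{n-1}}w-C\sum_{S\subset G}\big|[\Gamma]_T\cap[\p S]_T\big|.$$
\end{lem}

\begin{proof}
The union of the cubes of $G$ that do not meet $\Gamma$ contributes at least $-CMs^{n-1}/w$, by \eqref{locber}. So it suffices to treat a single cube $S$. Write $Z:=|[\Gamma]_T\cap[\p S]_T|$.

Choose a unit vector $\nu$ with $|D\chi_\Omega(S)|=-D\chi_\Omega(S)\cdot\nu$, and a grid of side $\ell$ with vertical direction $\nu$. By \eqref{mink} and averaging, we can translate this grid so that its faces carry no perimeter and
\begin{equation}\label{aver}
\sum_{Q\subset S}\big|[\Gamma]_{4nw}\cap[\p Q]_{4nw}\big|\le C\frac w\ell\,ws^{n-1}=C\frac{s^{n-1}}w.
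\end{equation}
We call $Q$ {\it mixed} if the closure of $Q^+$ meets $\Gamma$, and {\it inner} if $Q\subset S$ and $\dist(Q,\p S)\ge3n\ell$. By \eqref{mink}, $S$ contains at most $C(s/\ell)^{n-1}$ mixed cubes. By \eqref{per}, the perimeter of $\Omega$ in $S$ outside the inner mixed cubes is at most $CZ$.

In each column, group the inner mixed cubes into maximal runs of consecutive cubes. For a run $E$, the number $-D\chi_\Omega(E)\cdot\nu$ is the integral of $\chi_\Omega$ over its bottom minus the integral over its top. In particular it is at most $\ell^{n-1}$. There are at most $C(s/\ell)^{n-1}/w$ runs with more than $w-1$ cubes. There are at most $C\ell^{-n}Z$ runs with a mixed cube directly above or below them, since that cube is not inner.

Any other run has $-D\chi_\Omega(E)\cdot\nu\le0$, unless it forms a crossing with the cubes directly below and above it. If $m$ is the number of crossings obtained in this way, we conclude that
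$$m\,\ell^{n-1}\ge|D\chi_\Omega(S)|-Cs^{n-1}/w-CZ.$$

These crossings have no cube in common, because bottom cubes lie in $\Omega$ and top cubes in its complement. Their union $G'$ has at most $C(s/\ell)^{n-1}$ cubes. By \eqref{aver} and the definition of $\sigma$,
$$\int\zeta_{G'}e\ge\sigma m\,\ell^{n-1}-Cs^{n-1}/w.$$
Finally $\phi_S^2-\zeta_{G'}=\phi_S^2(1-\zeta_{G'})$, and \eqref{locber} gives $\int(\phi_S^2-\zeta_{G'})e\ge-Cs^{n-1}/w$.
\end{proof}

Let $u$ be the average of $\chi_\Omega$ over the cubes of side $s$ parallel to the axes,
$$u(x):=s^{-n}|\Omega\cap S_x|,\qquad S_x:=x+[-s/2,s/2]^n.$$
Then $u=\chi_\Omega$ outside $[\Gamma]_{ns}$, and $\nabla u(x)=s^{-n}D\chi_\Omega(S_x)$ a.e. We will average over the translations of the grid formed by such cubes. For Borel sets $E$, and any universal $C'$, this has the following effect:
\begin{equation}\label{avg}
\sum_{S_x:\,x\in E}|D\chi_\Omega(S_x)|\ \text{ has mean }\int_E|\nabla u|,\qquad\sum_S\big|E\cap[\p S]_{C'T}\big|\ \text{ has mean}\le C\frac Ts|E|.
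\end{equation}
Notice that $T^2/s=1/w$.

\begin{lem}[Flat wall]\label{wall}
There is a tame state which is free in $\{x_n<-T\}$ and empty in $\{x_n>T\}$, whose energy density is $2\ell$-periodic in $x'$, and whose energy per unit area is at most $\sigma+1/w$.
\end{lem}

\begin{proof}
This is clear if $\sigma=\sigma_0$. Otherwise take a crossing $Q_0,\dots,Q_m$ with cost at most $\sigma+1/w$. Choose coordinates so that it is centered at $0$ and $\nu=e_n$, and complete it to a grid. The reflections in the vertical hyperplanes of the grid generate a group which acts simply transitively on the columns. For $g$ in this group, assign the state $(g\Omega,U\circ g^{-1})$ to the cubes $gQ_0,\dots,gQ_m$. Assign the free state to all lower cubes and the empty state to all higher ones.

We have $|Y|\le C(m+1)w\ell^{n-1}$ per column. The conditions on $Q_0^+$ and $Q_m^+$ show that the overlaps with free or empty cubes do not contribute to $X$. If $x\in gQ_i^+\cap g'Q_j^+$ with $g\neq g'$, then the points $g^{-1}x$ and $g'^{-1}x$ are at distance at most $2\sqrt n\,w$. If exactly one of them is in $\Omega$, then $g^{-1}x\in[\Gamma]_{4nw}\cap[\p Q_i]_{4nw}$. So for $C_0$ large, \eqref{glue} bounds the energy per column by $\sum_i\mathcal E(Q_i)$.
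\end{proof}

Next we use the wall to approximate an open set $F$ of finite perimeter. Given a cube $S$ of side $s$, let $3S$ be the concentric cube of side $3s$. We assign a state $(A_S,V_S)$ to $S$ as follows.
\begin{itemize}
\item $S$ is {\it pure} if $3S\cap\p F=\emptyset$. It gets the free state if $S\subset F$, and the empty state otherwise.
\item $S$ is {\it flat} if it is not pure, and $(F\sd\Pi)\cap3S\subset[\p\Pi]_1$ for some half-space $\Pi$. It gets the wall, moved by a rigid motion that takes $\{x_n<0\}$ to $\Pi$.
\item Any other cube is {\it bad}, and it gets the empty state.
\end{itemize}

\begin{lem}[Upper bound]\label{recov}
For a universal $C_1$ and every $S$,
$$\int\phi_S^2\,e_S\le(\sigma+1/w)\,P(F,\operatorname{int}S)+C\,\big|[\p F]_{C_1T}\cap[\p S]_{C_1T}\big|.$$
If $S$ is not bad, then $\chi_{A_S}=\chi_F$ and $|V_S|^2=\rho\chi_F$ in $S^+\setminus[\p F]_{C_1T}$.
\end{lem}

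\begin{proof}
Only flat cubes need an argument. Divide the slab $[\p\Pi]_T$ into period cells. A cell that meets $S^+$ lies in $3S$, so its bottom is in $F$ and its top is not. Hence it carries perimeter of $F$ at least $(2\ell)^{n-1}$, and it lies in $[\p F]_{C_1T}$. This gives the last claim.

The cells where $\phi_S\equiv1$ contribute the first term on the right. The other cells that meet $S^+$ lie in $[\p S]_{C_1T}$. By tameness, each contributes at most $C$ times its volume.
\end{proof}

\subsection{The global estimate}

\begin{prop}\label{ball}
If $r\ge s^3$, there is a bounded state with
$$J(A,V)\le(\sigma+C/w)P(B_r),\qquad|N(V)-\rho|B_r||\le CTr^{n-1}.$$
Moreover $\sigma\ge c$.
\end{prop}

\begin{proof}
Take $F=B_r$ and glue the states above on a grid of side $s$. There are no bad cubes, and at most $C(r/s)^{n-1}$ flat ones. Adjacent pure cubes carry the same state, so $|Y|\le Cwr^{n-1}$. By Lemma \ref{recov}, $X$ lies in the union of the sets $[\p F]_{C_1T}\cap[\p S]_{C_1T}$. By \eqref{avg}, for some translation of the grid these sets have total measure at most $Cr^{n-1}/w$. The two bounds now follow from \eqref{glue} and Lemma \ref{recov}.

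Since $|A|\ge cr^n$, Proposition \ref{coercive} and \eqref{iso} give $J(A,V)\ge cr^{n-1}$. Hence $\sigma\ge c-C/w$.
\end{proof}

\noindent{\it Proof of Theorem \ref{second} and of \eqref{haus}.}
By \eqref{per} and \eqref{mink}, $P(\Omega)\le CR^{n-1}$. This is the perimeter bound.

Let $k$ be large, $w:=R^{1/30}$ and $\tau:=1/(60n)$. By Proposition \ref{lambda},
\begin{equation}\label{lam}
\Lambda\le CR^{\tau/4-1},\qquad r_*\ge cR^{1-\tau/4}.
\end{equation}
Set $\sigma_k:=m_k/P(B_R)$. We apply Lemma \ref{lower} with $G=\R^n$, average, and use \eqref{mink}. We get
\begin{equation}\label{low}
\sigma\int|\nabla u|\le(\sigma_k+C/w)P(B_R).
\end{equation}
Next let $k/2\le j\le2k$. We use the state of Proposition \ref{ball}, with $\rho|B_r|=j$, in \eqref{almost} for the index $j$. Since $TR^{\tau/4-1}\le1/w$, we obtain
\begin{equation}\label{up}
\sigma_j\le\sigma+C/w.
\end{equation}

The sets $E_t:=\{u>t\}$, $0<t<1$, satisfy $|E_t\sd\Omega|\le CsR^{n-1}$. By \eqref{virial} their volume is $(1+O(1/w))|B_R|$. The coarea formula and the isoperimetric inequality give $\int|\nabla u|\ge(1-C/w)P(B_R)$, so $\sigma\le\sigma_k+C/w$. Therefore
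$$\sigma_k\ge c,\qquad\sigma_j\le\sigma_k+CR^{-1/30}\quad\text{for }k/2\le j\le2k.$$
We can exchange $j$ and $k$, and sum over dyadic values. We find that $\sigma_k=\sigma_\infty+O(R^{-1/30})$ with $\sigma_\infty>0$. By \eqref{virial} and scaling,
$$\Sigma_k(\Omega_k)=\frac n{n+2}(\rho|B_1|)^{-2/n}(k+m_k)^{1+2/n},$$
and Theorem \ref{second} follows.

By \eqref{low}, \eqref{up} with $j=k$, and $\sigma\ge c$, some level set has $P(E_t)\le(1+C/w)P(B_R)$. The quantitative isoperimetric inequality \cite{FMP} states that for each set $E$ there is a ball $B$ of the same volume with
$$\left(\frac{|E\sd B|}{|B|}\right)^2\le C\left(\frac{P(E)}{P(B)}-1\right).$$
So after a translation $|\Omega\sd B_R|\le Cw^{-1/2}R^n=CR^{n(1-\tau)}$. By \eqref{lam} we can use \eqref{dens} at scale $CR^{1-\tau}$, and we see that $\Gamma\subset[\p B_R]_{CR^{1-\tau}}$. Hence
\begin{equation}\label{trap}
B_{R-CR^{1-\tau}}\subset\Omega\subset B_{R+CR^{1-\tau}},
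\end{equation}
which is \eqref{haus} for any $\alpha\le\tau$.\qed

\section{Improvement of flatness}

\subsection{Almost minimal sets}
A set $E$ is {\it $(\beta,\nu)$-flat} in $B_r(x)$, with $\nu$ a unit vector, if in this ball
$$\{(y-x)\cdot\nu<-\beta r\}\subset E\subset\{(y-x)\cdot\nu\le\beta r\}.$$
It is {\it $\beta$-flat} if this holds for some $\nu$. A set $F$ is a {\it $\kappa$-minimizer} in an open set $O$ if
$$P(F,O)\le P(F',O)+\kappa|F\sd F'|\qquad\text{whenever }F\sd F'\Subset O.$$
We use the following classical results of De Giorgi, Almgren and Tamanini, see \cite[Chapters 21--26]{M}. The set $F$ can be taken open, with $\p F\cap O$ the support of its perimeter measure. Below $x\in\p F$, $B_r(x)\subset O$ and $\kappa r\le1$.

\smallskip
(M1) {\it Density.} Both $F$ and its complement have measure at least $cr^n$ in $B_r(x)$, and $cr^{n-1}\le P(F,B_r(x))\le Cr^{n-1}$.

(M2) {\it Compactness.} A sequence of $\kappa$-minimizers has a subsequence which converges to a $\kappa$-minimizer, with local Hausdorff convergence of the boundaries and weak convergence of the perimeter measures. The reduced boundary of a $\kappa$-minimizer is a $C^1$ hypersurface, relatively open in its boundary.

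(M3) {\it Flatness.} There is a universal $\eps_0\in(0,1)$ with the following property. If $F$ is $(\beta,\nu)$-flat in $B_r(x)$ and $\beta':=\beta+\sqrt{\kappa r}\le2\eps_0$, then for some $\nu'$ with $|\nu'-\nu|\le C\beta'$ and all $\eta\in(0,1)$ it is $(C\eta^{1/4}\beta',\nu')$-flat in $B_{\eta r}(x)$.

\smallskip
We also need the standard consequence that the points which are not flat form a small set.

\begin{lem}\label{porous}
There is a universal $\vartheta>0$ such that the following holds. Let $F$ be a $\kappa$-minimizer in $B_{4t}$, with $\kappa t\le1$, and let $t'\le t$. Then the points $x\in\p F\cap B_t$ such that $F$ is not $\eps_0$-flat in $B_r(x)$ for any $r\in[t',t]$ can be covered by $C(t/t')^{n-1-\vartheta}$ balls of radius $t'$.
\end{lem}

\begin{proof}
By scaling and iteration, it suffices to find a universal $\eta\le1/4$ such that for $t=1$, $t'=\eta$ these points can be covered by $\frac12\eta^{1-n}$ balls of radius $\eta$ centered at such points.

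Otherwise there are $1$-minimizers $F_j\to F$ for which this fails with $\eta_j\to0$. Given $\delta>0$, take a compact subset $K$ of the reduced boundary of $F$ in $\overline B_2$ with $P(F,\overline B_2\setminus K)<\delta$. By (M2) there are $r,d\in(0,1)$ such that, for large $j$, the set $F_j$ is $\eps_0$-flat in $B_r(x)$ for all $x\in[K]_{2d}$. So the exceptional points of $F_j$ lie outside $[K]_{2d}$. By (M1), a maximal $\eta_j$-separated set of them has at most
$$C\eta_j^{1-n}P(F_j,\overline B_2\setminus[K]_d)\le C\delta\,\eta_j^{1-n}$$
elements, for large $j$. This is a contradiction if $\delta$ is small.
\end{proof}

\subsection{Approximation}
From now on $k$ is large and
$$r_1:=R^{1-\tau/2}.$$
By \eqref{lam}, $r_1\le r_*$ and $\Lambda r_1\le CR^{-\tau/4}$. The approximating set is found by penalization, as in the selection principle of Cicalese and Leonardi \cite{CL}.

\begin{prop}\label{approx}
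There is a small universal $a>0$ such that, in any ball $B_r$ with $C\le r\le r_1$, there is a $\kappa$-minimizer $F$ with
$$\kappa r=r^{-a/2},\qquad|(F\sd\Omega)\cap B_r|\le Cr^{n-a/2}.$$
\end{prop}

\begin{proof}
We use Section 4 with
$$w:=r^a,\qquad a:=\min\{\tau/4,\ \vartheta/40\}.$$
Then $\Lambda r\le C/w$, $sw\le r^{\vartheta/4}$ and $s^6\le r^{1/4}$. Let $\kappa:=w^{-1/2}/r$, and let $g:=\kappa$ in $B_r$ and $g:=r^{-1/2}$ outside $B_r$. Let $F\subset B_{4r}$ minimize
\begin{equation}\label{pen}
P(F,B_{4r})+\int_{B_{4r}}g\,|\chi_F-\chi_\Omega|.
\end{equation}
It is a $\kappa$-minimizer in $B_r$ and an $r^{-1/2}$-minimizer in $B_{4r}$. By \eqref{per} and \eqref{mink}, the minimum is at most $P(\Omega,B_{4r})\le Cr^{n-1}$. With (M1) this gives
\begin{equation}\label{minkF}
|[\p F]_t\cap B_{3r}|\le Ctr^{n-1}\quad(t\le\sqrt r),\qquad|(F\sd\Omega)\cap B_{4r}\setminus B_r|\le Cr^{n-1/2}.
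\end{equation}

\smallskip
{\it Step 1: Bad cubes.} Let $t=\eps_0^2\sqrt r$ and $t'=r^{1/4}$. Suppose that $3S$ contains a point $x\in\p F\cap B_{3r}$ at which $F$ is $\eps_0$-flat at some scale in $[t',t]$. By (M3), $F$ is $C(s/t')^{1/4}$-flat in $B_{3ns}(x)$. Since $Cs(s/t')^{1/4}<1$, the cube $S$ is flat.

We cover $\p F\cap B_{3r}$ by $C(r/t)^{n-1}$ balls of radius $t$ and apply Lemma \ref{porous}. The remaining points are covered by $Cr^{-\vartheta/4}(r/t')^{n-1}$ balls of radius $t'$. By (M1), each of these accounts for at most $C(t'/s)^{n-1}$ cubes. So in any grid of side $s$, the bad cubes centered in $B_{2r}$ have total volume at most
$$Cs\,r^{-\vartheta/4}r^{n-1}\le Cr^{n-1}/w.$$

\smallskip
{\it Step 2: A good sphere.} Let
$$W:=\big([\Gamma]_{4ns}\cup[\p F]_{4ns}\cup(F\sd\Omega)\big)\cap B_{3r}\setminus B_r,$$
so that $|W|\le Cr^{n-1/2}$. By averaging over the radius, there is a concentric ball $B$, between $B_{3r/2}$ and $B_{2r}$, such that both traces of $\chi_F$ on $\p B$ agree with $\chi_F$ and
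\begin{equation}\label{sphere}
\mathcal H^{n-1}(W\cap\p B)+|W\cap[\p B]_{4ns}|+P(F,[\p B]_{4ns})\le Csr^{n-3/2}\le Cr^{n-1}/w.
\end{equation}

\smallskip
{\it Step 3: Minimality of $\Omega$.} Take a grid of side $s$ parallel to the axes, and let $G$ be the union of its cubes centered in $B$. To the cubes of $G$ we assign the states associated with $F$, and to all others we assign $(\Omega,U)$. The glued state has $|N(V)-k|\le Cr^n$, and $|Y|\le Cwr^{n-1}$ by \eqref{minkF}.

By Lemma \ref{recov}, the set $X$ is covered by the enlarged bad cubes, by $W\cap[\p B]_{4ns}$, and by the sets $[\p F]_{C_1T}\cap[\p S]_{C_1T}$ with $S\subset G$. We insert \eqref{glue} in \eqref{almost} and cancel $\int(1-\zeta_G)e$. By Lemma \ref{recov}, Step 1 and \eqref{sphere},
$$\int\zeta_Ge\le\sigma P(F,B)+C\frac{r^{n-1}}w+C\sum_{S\subset G}\big|[\p F]_{C_1T}\cap[\p S]_{C_1T}\big|.$$
We bound the left side by Lemma \ref{lower}, where $M\le C(r/s)^{n-1}$. Then we average over the translations of the grid, using \eqref{avg}, \eqref{mink} and \eqref{minkF}. Since $\sigma\ge c$, we obtain
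\begin{equation}\label{one}
\int_B|\nabla u|\le P(F,B)+Cr^{n-1}/w.
\end{equation}

\smallskip
{\it Step 4: Minimality of $F$.} Consider the function equal to $u$ in $B$ and to $\chi_F$ outside $B$. We use its level sets as competitors in \eqref{pen} and integrate over the levels in $(0,1)$. Since $u=\chi_F$ on $\p B\setminus W$,
$$P(F,B)+\kappa|(F\sd\Omega)\cap B_r|\le\int_B|\nabla u|+\mathcal H^{n-1}(W\cap\p B)+r^{-1/2}|[\Gamma]_{ns}\cap B|.$$
The last two terms are at most $Cr^{n-1}/w$. Together with \eqref{one}, this gives
$$|(F\sd\Omega)\cap B_r|\le\frac{Cr^{n-1}}{\kappa w}=Cr^nw^{-1/2}.\qedhere$$
\end{proof}

\subsection{The iteration}
We set $\alpha:=a/(2n)$. Notice that $\alpha\le\tau/2$.

\begin{lem}[Improvement of flatness]\label{improve}
There are universal $\beta_*,\eta\in(0,1)$ and $\bar r$ such that the following holds. Let $x\in\Gamma$ and $\bar r\le r\le r_1$. If $\Omega$ is $(\beta,\nu)$-flat in $B_r(x)$ with $\beta\le\beta_*$, then it is $(\beta/2+Cr^{-\alpha},\nu')$-flat in $B_{\eta r}(x)$, with
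$$|\nu'-\nu|\le C(\beta+r^{-\alpha}).$$
\end{lem}

\begin{proof}
Let $x=0$, let $F$ be given by Proposition \ref{approx}, and set $\eps:=C_2r^{-\alpha}$ with $C_2$ large universal. By \eqref{dens}, a ball of radius $\eps r$ centered in $\overline\Omega$ contains a subset of $\Omega$ of measure $c(\eps r)^n$. This is larger than $|(F\sd\Omega)\cap B_r|$. So every point of $\overline\Omega\cap B_{3r/4}$ is within $\eps r$ of $F$. The same holds for the complements and, by (M1), with $\Omega$ and $F$ exchanged.

In particular there is $x_1\in\p F$ with $|x_1|\le\eps r$, and $F$ is $(2\beta+C\eps,\nu)$-flat in $B_{r/2}(x_1)$. Also $\sqrt{\kappa r}\le\eps$. If $\beta_*$ is small and $\bar r$ is large, then (M3) shows that $F$ is $(C\eta^{1/4}(\beta+\eps),\nu')$-flat in $B_{2\eta r}(x_1)$ for $\eta<1/4$, with $|\nu'-\nu|\le C(\beta+\eps)$. Hence, if $\eps\le\eta/2$, the set $\Omega$ is
$$\big(C\eta^{1/4}(\beta+\eps)+C\eps/\eta,\ \nu'\big)\text{-flat in }B_{\eta r}.$$
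We fix $\eta$ so that $C\eta^{1/4}\le1/2$, and then we enlarge $\bar r$.
\end{proof}

\noindent{\it Proof of Theorem \ref{main}.}
Only \eqref{lip} remains. Let $x\in\Gamma$ and $\nu_1:=x/|x|$. By \eqref{trap}, $\Omega$ is $(\beta_1,\nu_1)$-flat in $B_{r_1}(x)$, with
$$\beta_1=C\left(\frac{R^{1-\tau}}{r_1}+\frac{r_1}R\right)\le Cr_1^{-\alpha}.$$
Let $r_j:=\eta^{j-1}r_1$. We apply Lemma \ref{improve} repeatedly, as long as $r_j$ is larger than a universal constant. By induction, $\Omega$ is $(Cr_j^{-\alpha},\nu_j)$-flat in $B_{r_j}(x)$, and
$$|\nu_j-\nu_1|\le C\sum_{i<j}r_i^{-\alpha}\le Cr_j^{-\alpha}.$$
Therefore, for $y\in\Gamma$ with $|y-x|<r_1$,
$$|(y-x)\cdot\nu_1|\le C(1+|y-x|)^{1-\alpha}.$$
In this range $|y|-|x|$ differs from $(y-x)\cdot\nu_1$ by at most $C|y-x|^2/R\le C|y-x|^{1-\alpha}$. So
$$\big||x|-|y|\big|\le C(1+|x-y|)^{1-\alpha}.$$
For $|y-x|\ge r_1$ the same inequality follows from \eqref{trap}, since $R^{1-\tau}\le r_1^{1-\alpha}$. Rescaling $\Omega$ to volume $|B_1|$ gives \eqref{lip}.\qed

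\medskip
\noindent{\it Proof of Corollary \ref{graph}.}
Write $\hat x=x/|x|$. For $x,y\in\p\Omega_k$ we have $|x-y|\le||x|-|y||+2|\hat x-\hat y|$. So \eqref{lip} and Young's inequality give
$$\big||x|-|y|\big|\le\eps|\hat x-\hat y|+C(n,\eps)h.$$
Let $g(\omega):=\min\{|y|+\eps|\omega-\hat y|:\ y\in\p\Omega_k\}$. Then $0\le|x|-g(\hat x)\le C(n,\eps)h$ on $\p\Omega_k$. Since $\Omega_k$ is bounded and contains $0$, the two inclusions follow.\qed

\end{document}
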